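\documentclass{amsart}
\usepackage{amssymb}
\usepackage{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ctop}{\mathcal{C}^{\mathrm{top}}}
\newcommand{\wt}{\widetilde}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\Alt}{{\textstyle\bigwedge^2}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\brho}{\bar\rho}

\title{Cables of the figure-eight knot via nilpotent $L^2$-signatures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that no $(2n,1)$-cable of the figure-eight knot is topologically slice, and that its $(p,q)$-cables with $p\ge 2$ and $q\ge 1$ are linearly independent in the topological concordance group. More generally, if a knot has finite order in this group and is not algebraically slice, then all of its nontrivial cables have infinite order. The proofs rest on a splitting formula for von Neumann $\rho$-invariants along tori, applied to nilpotent-by-cyclic quotients of a slice disk group. The same method proves Rudolph's conjecture that algebraic knots are linearly independent.
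\end{abstract}

\maketitle

\section{Introduction}

Building on the work of Casson and Gordon on monodromies of fibered ribbon knots~\cite{CG83}, Miyazaki~\cite[Examples 1 and 2]{Miy94} found two families of non-ribbon knots that have become test cases for the slice-ribbon conjecture. One consists of the connected sums of iterated torus knots whose summands do not cancel in pairs. The other is obtained by taking $(2n,1)$-cables of knots that are fibered, negative amphichiral, and have irreducible Alexander polynomial. The simplest such companion is the figure-eight knot $E$. We write $K_{p,q}$ for the $(p,q)$-cable of $K$, where $p$ is the winding number and $q$ is coprime to $p$.

Much is known about the cables of $E$ in the smooth category. Hom, Kang, Park, and Stoffregen~\cite{HKPS22} proved that the knots $E_{2n+1,1}$, $n\geq 1$, are linearly independent. Dai, Kang, Mallick, Park, and Stoffregen~\cite{DKMPS24} proved that $E_{2,1}$ has infinite order (see also~\cite{ACMPS23}). Kang, Park, and Taniguchi used real Seiberg--Witten theory to show that $E_{2n,1}$ is not smoothly slice for odd $n$~\cite{KPT24}, and later that every nontrivial cable of $E$ has infinite smooth order~\cite{KPT25} (see also~\cite{Hak26}). These arguments do not apply to locally flat disks, and the knots $E_{2n,1}$ are algebraically slice. Our main result holds in the topological concordance group $\Ctop$.

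\begin{thm}\label{thm:eight}
The knots $E_{p,q}$ with $p\ge2$ and $q\ge1$ are linearly independent in $\Ctop$. In particular, $E_{2n,1}$ is not topologically slice for any $n\ge1$.
\end{thm}

To our knowledge, the independence is new even smoothly. We also know of no earlier proof that any $E_{2n,1}$ is not topologically slice.\footnote{Brejevs~\cite{Bre26} has very recently obstructed topological sliceness for a thousand previously undecided knots with at most $19$ crossings, using twisted Alexander polynomials. The knot $E_{2,1}$ has $17$ crossings, and we have not checked whether it is among them.} Theorem~\ref{thm:eight} is a special case of the following.

\begin{thm}\label{thm:main}
Let $K$ be a knot of finite order in $\Ctop$.
\begin{enumerate}
\item If $K$ is not algebraically slice, then every cable $K_{p,q}$ with $p\ge2$ has infinite order in $\Ctop$.
\item If the Alexander polynomial of $K$ is nontrivial and irreducible, then the knots $K_{p,q}$ with $p\ge2$ and $q\ge1$ are linearly independent in $\Ctop$.
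\end{enumerate}
\end{thm}

A negative amphichiral knot has order at most two, so Theorem~\ref{thm:main} covers all of Miyazaki's second family, and fiberedness is not needed. The method also settles the first family.

\begin{thm}\label{thm:torus}
If a connected sum of nontrivial iterated torus knots is topologically slice, then its summands can be grouped into pairs of the form $K\#-K$. In particular, the nontrivial algebraic knots are linearly independent in $\Ctop$.
\end{thm}

The smooth version of the last assertion is Rudolph's conjecture~\cite{Rud76}. Litherland~\cite{Lit79} proved it for torus knots, and Livingston and Melvin~\cite{LM83} showed that it fails in the algebraic concordance group. Further infinite families were treated with metabelian invariants by Hedden, Kirk, and Livingston~\cite{HKL12} and by Conway, Kim, and Politarczyk~\cite{CKP23}.

Our obstruction is the vanishing theorem of Cochran, Orr, and Teichner~\cite{COT03} for the $\rho$-invariants of a slice knot. The difficulty in using it is that the coefficient system depends on an unknown disk. The zero-surgery on a cable, however, splits along tori, and we show that the contribution of its Seifert fibered part depends only on which of these tori inject into the coefficient group (Proposition~\ref{prop:split}). Each torus that injects contributes one third of a rational weight. For a fibered knot, this weight is the fractional Dehn twisting of the monodromy, which also figures in the study of ribbon disks~\cite{Miy94,AR26}. Because prime power covers of a slice disk exterior are rational homology circles, two-step nilpotent quotients of its commutator subgroup let us control which tori inject. For $E_{2,1}$, the fiber group of $E$ maps onto a Heisenberg group, and the resulting $\rho$-invariant is $\pm 2/3$.

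The main theorem of~\cite{KPT24} says more than smooth nonsliceness: for odd $n$, it excludes smoothly immersed disks whose only singularities are negative transverse double points. This refinement has no topological analogue (Remark~\ref{rem:clasp}). We extend it to all $n$ by combining the gauge-theoretic results of~\cite{KMT21,KPT25} with a resolution of singularities.

\begin{thm}\label{thm:clasp}
For all $n,c\ge1$, the connected sum of $c$ copies of $E_{2n,1}$ bounds no smoothly immersed disk in $B^4$ whose only singularities are negative transverse double points.
\end{thm}

\subsection*{Notation and conventions}
Until Section~\ref{sec:remarks}, ``slice'' means topologically slice. We write $-K$ for the reversed mirror image of $K$, $X_K$ for its exterior, and $M_K$ for its zero-surgery. Homology has rational coefficients unless stated otherwise, modules are over $\Q[t^{\pm1}]$, and $\Phi_m$ is the $m$th cyclotomic polynomial. We call $m$ \emph{good} if it is $1$ or a prime power.

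\section{Some topological facts}

\subsection{Alexander modules and bivectors}
For a space $Y$ with a class $u\in H^1(Y;\Z)$, let $\wt Y$ be the associated $\Z$-cover, with deck transformation $t$. It is disconnected if $u$ is not primitive.

Let $A_K=H_1(\wt X_K)=H_1(\wt M_K)$ be the Alexander module of $K$. Lift a Seifert surface, choose a symplectic basis $a_j,b_j$ for it, and put
\[
\omega_K=\sum_j a_j\wedge b_j\in\Alt A_K .
\]
This bivector is the cup product pairing on $H^1(\wt M_K)$, so it is $t$-invariant and nondegenerate~\cite{Mil68}. We give $A_K$ the dual symplectic form. A \emph{metabolizer} is a $t$-invariant Lagrangian subspace. The knot $K$ is algebraically slice exactly when $A_K$ has a metabolizer~\cite{Mil68,Lev69}. A module with a metabolizer has order of the form $f(t)f(t^{-1})$.

If $u$ takes the value $d>0$ on the meridian of $X_K$, then the first homology of the corresponding $\Z$-cover is the orthogonal sum
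\[
\Ind_dA_K=A_K\oplus tA_K\oplus\dots\oplus t^{d-1}A_K,
\]
where $\tau=t^d$ acts on $A_K$ as the usual deck transformation. The satellite formulas (see~\cite{LM85}) give orthogonal decompositions
\[
A_{K\#K'}=A_K\oplus A_{K'},\qquad A_{K_{p,q}}=A_{T_{p,q}}\oplus\Ind_pA_K,
\]
in which the summands belonging to $K$ and $K'$ are induced by the inclusions of their exteriors.

For a finite-dimensional symplectic space $A$, we identify $\Alt A$ with the self-adjoint endomorphisms of $A$ by
\[
(x\wedge y)(v)=\langle x,v\rangle y-\langle y,v\rangle x .
\]
Isometries then act on $\Alt A$ by conjugation. If $A_K$ is an orthogonal summand of $A$, then $\omega_K$ is the orthogonal projection onto it.

\begin{lem}\label{lem:linear}
Let $A$ be a finite-dimensional symplectic space over $\Q$.
\begin{enumerate}
\item An element $s\in\Alt A$ vanishes in $\Alt(A/N)$ if and only if $s(N^\perp)\subset N$.
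\item If the orthogonal projection onto a symplectic subspace $A'$ preserves a Lagrangian $P$, then $P$ is the sum of a Lagrangian of $A'$ and a Lagrangian of $A'^\perp$.
\item If $N_1,N_2$ are isotropic and $(N_1+N_2)^\perp\subset N_1+N_2$, then $L=N_1+(N_2\cap N_1^\perp)$ is Lagrangian.
\item Let $t$ be an isometry of $A$, let $P$ be a metabolizer, and let $s\in\Alt A$ be fixed by $t^d$. Let $\zeta$ be a primitive $m$th root of unity, where $m\mid d$. Then the $\Phi_m$-primary component of $s$ vanishes in $\Alt(A/P)$ if and only if the operator
\[
s_\zeta=\sum_{k=0}^{d-1}\zeta^k\,t^kst^{-k}
\]
preserves $P\otimes\C$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), the dual of $A/N$ is $N^\perp$, on which the image of $s$ is the form $\langle sv,v'\rangle$. In (2), $P$ is the sum of its intersections with $A'$ and $A'^\perp$. These are isotropic, hence Lagrangian by counting dimensions. In (3), $L$ is isotropic, and
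\[
L^\perp=N_1^\perp\cap(N_2^\perp+N_1)=N_1+(N_1^\perp\cap N_2^\perp)\subset N_1+\big((N_1+N_2)\cap N_1^\perp\big)=L.
\]
In (4), $s_\zeta/d$ is the component of $s$ in the $\zeta^{-1}$-eigenspace of $t$. The $\Phi_m$-primary component is the sum of its Galois conjugates, which lie in distinct eigenspaces. Now apply (1) over $\C$.
\end{proof}

\subsection{Slice disk exteriors}\label{subsec:disk}
By a \emph{rational homology circle} we mean a space homotopy equivalent to a finite complex and having the rational homology of $S^1$. For such a space $Y$, with $u$ primitive, the Wang sequence shows that $H_*(\wt Y)$ is finite-dimensional and that $t-1$ is invertible on $H_1(\wt Y)$ and $H_2(\wt Y)$.

Let $W$ be the exterior of a slice disk for a knot $J$, so that $\partial W=M_J$. We use two classical facts. First, the kernel of $A_J\to H_1(\wt W)$ is a metabolizer~\cite{Mil68}. Second, for good $m$ the $m$-fold cyclic cover $W_m$ is a rational homology circle~\cite{CG86}. Hence $H_1(\wt W)$ and $H_2(\wt W)$ have no $\Phi_m$-primary part when $m$ is good.

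\subsection{Nilpotent quotients}\label{subsec:nil}
Let $Y$ be connected with $u$ primitive, and put $\pi=\pi_1(\wt Y)$. Let $\fn(Y)$ be the rational Malcev Lie algebra of $\pi/[\pi,[\pi,\pi]]$. It is a group under $x\cdot y=x+y+\frac12[x,y]$, and the natural homomorphism $\pi/[\pi,[\pi,\pi]]\to\fn(Y)$ has the torsion subgroup as its kernel. Stallings' exact sequence~\cite{Sta65} gives an exact sequence of modules
\begin{equation}\label{eq:stallings}
H_2(\wt Y)\longrightarrow\Alt H_1(\wt Y)\xrightarrow{\ [\,,\,]\ }\fn(Y)\longrightarrow H_1(\wt Y)\longrightarrow0 .
\end{equation}
Here $t$ acts on $\fn(Y)$ through conjugation by a fixed loop on which $u$ equals $1$.

If $\fa\subset\fn(Y)$ is a $t$-invariant ideal, then the kernel of $\pi\to\fn(Y)/\fa$ is normal in $\pi_1(Y)$. We denote the quotient map by
\[
\phi_\fa\colon\pi_1(Y)\to\Gamma_\fa .
\]
The group $\Gamma_\fa$ has a torsion-free nilpotent normal subgroup with quotient $\Z$. It is therefore poly-(torsion-free abelian), or PTFA.

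Suppose that $X_K\subset Y$ and that $u$ is positive on the meridian of $K$. The longitude of $K$ is $\prod_j[a_j,b_j]$. Thus \emph{$\phi_\fa$ kills the longitude if and only if the image of $\omega_K$ in $\fn(Y)$ lies in $\fa$.} Taking primary parts in~\eqref{eq:stallings} gives our means of detecting this image.

\begin{lem}\label{lem:good}
Suppose that $Y$ is a slice disk exterior and $m$ is good, or that $Y$ is a rational homology circle and $m=1$. Then the bracket maps the $\Phi_m$-primary part of $\Alt H_1(\wt Y)$ isomorphically onto that of $\fn(Y)$. \qed
\end{lem}

\section{Review of the $\rho$-invariant and a splitting formula}

\subsection{The $\rho$-invariant}
Let $M$ be a closed oriented $3$-manifold and $\phi$ a homomorphism from $\pi_1(M)$ to a countable group. Cheeger and Gromov~\cite{ChG85} defined $\rho(M,\phi)\in\mathbb R$ as the difference of the $L^2$ and ordinary eta invariants of the signature operator. If $M$ is disconnected, we take one homomorphism for each component and add the results. We use the following standard properties; see~\cite{COT03,Cha16}.
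\begin{itemize}
\item[(R1)] The number $\rho(M,\phi)$ depends only on $M$ and $\ker\phi$, and it changes sign with the orientation.
\item[(R2)] If $M=\partial Z$ and $\phi$ extends over the compact oriented $4$-manifold $Z$, then $\rho(M,\phi)=\sign^{(2)}(Z,\phi)-\sign(Z)$.
\item[(R3)] Let $\alpha$ be an epimorphism from $\pi_1(M)$ to a group of finite order $r$, with $\ker\phi\subset\ker\alpha$, and let $M'$ be the associated cover. Then $\rho(M',\phi)=r\big(\rho(M,\phi)-\rho(M,\alpha)\big)$.
\item[(R4)] Let $W$ be a compact oriented topological $4$-manifold which is a rational homology circle, with connected boundary $M$ and $H_1(M)\to H_1(W)$ an isomorphism. If $\phi$ extends to a homomorphism from $\pi_1(W)$ to a PTFA group, then $\rho(M,\phi)=0$~\cite[Theorem 4.2]{COT03}.
\end{itemize}
Property (R3) holds because an $L^2$ eta invariant is an integral over a fundamental domain.

Given $u\in H^1(M;\Z)$, we call $\phi$ \emph{admissible} if its image is torsion-free and $\ker\phi\subset\ker u$. We use the same word when $M$ has boundary. For closed $M$, set
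\[
\brho(M,\phi)=\rho(M,\phi)-\rho(M,u).
\]
By (R3), if $u$ is primitive and $M_r$ is the $r$-fold cyclic cover it defines, then
\begin{equation}\label{eq:mult}
\brho(M_r,\phi)=r\,\brho(M,\phi).
\end{equation}

Let $T$ be a torus in $M$ with $u|_T\ne0$. Write $u(H_1(T;\Z))=d_T\Z$ with $d_T>0$, and let $\lambda_T$ generate the kernel of $u$ on $H_1(T;\Z)$. On $\pi_1(T)$, an admissible $\phi$ is either injective or has kernel $\langle\lambda_T\rangle$. In the first case we say that $T$ \emph{survives}.

\subsection{Three lemmas}
Cut-and-paste formulas like the next one are known for finite-dimensional representations; see~\cite{Tof20}. For $L^2$ invariants of mapping tori of Dehn twists, compare~\cite{CHH12}.

\begin{lem}\label{lem:cut}
For $i=0,1$, let $M^i=X\cup Q_i$ be a closed oriented $3$-manifold, glued along a union of tori $\partial X$, with a class $u_i$ and an admissible $\phi_i$. The manifolds may be disconnected. Suppose that $u_0|_X=u_1|_X$, that this class is nonzero on each torus of $\partial X$, and that $\phi_0$ and $\phi_1$ have the same kernel on each component of $X$. Then $B=Q_1\cup-Q_0$ carries a class $u$ extending the $u_i|_{Q_i}$, and an admissible $\phi$ with the same kernel as $\phi_i$ on each component of $Q_i$, such that
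\[
\brho(M^1,\phi_1)-\brho(M^0,\phi_0)=\brho(B,\phi).
\]
\end{lem}

\begin{proof}
Let $Z=(M^0\times[0,1])\cup(X\times[1,2])\cup(M^1\times[2,3])$, so that $\partial Z=M^1\sqcup-M^0\sqcup-B$. The classes $u_i$ extend to a class $u$ on $Z$. We may work with one component of $Z$ at a time.

Let $\phi\colon\pi_1(Z)\to G$ be the quotient by the normal closure of the kernels of $\phi_0$ and $\phi_1$. Then $u$ factors through $G$. The group $G$ is the fundamental group of a graph of groups. Its vertex groups are the images of the $\phi_i$, and its edge groups are the images of the fundamental groups of the components of $X$. The edge maps are injective by hypothesis. Hence the vertex groups inject into $G$, and $G$ is torsion-free.

Up to homotopy, $Z$ is the union of $X$, $Q_0$, and $Q_1$ along $\partial X$. Each torus of $\partial X$ has infinite image in $G$, so its $L^2$-Betti numbers vanish. By the Mayer--Vietoris sequence, the second $L^2$-homology of $Z$ comes, up to dimension zero, from $X$, $Q_0$, and $Q_1$. These can be pushed into $\partial Z$, so $\sign^{(2)}(Z,\phi)=0$. In the same way $\sign^{(2)}(Z,u)=0$. Apply (R2) to $\phi$ and to $u$, and subtract.
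\end{proof}

\begin{lem}\label{lem:product}
Let $\Sigma$ be a closed oriented surface, and let $u$ be a nonzero class on $\Sigma\times S^1$ that vanishes on $\Sigma$. Then $\brho(\Sigma\times S^1,\phi)=0$ for every admissible $\phi$.
\end{lem}

\begin{proof}
The kernels of $\phi$ and $u$ lie in $\pi_1(\Sigma)$. A reflection of $S^1$ preserves them and reverses the orientation, so (R1) applies.
\end{proof}

\begin{lem}\label{lem:nil}
Let $D_e$ be the disk bundle over the torus with Euler number $e$, and let $\lambda$ be the fiber of $B_e=\partial D_e$. Let $u\ne0$ satisfy $u(\lambda)=0$, and let $\phi$ be admissible. Then $\brho(B_e,\phi)$ equals $e/3$ if $\phi(\lambda)\ne1$, and $0$ otherwise.
\end{lem}

\begin{proof}
The case $e=0$ follows from Lemma~\ref{lem:product}, and by (R1) we may assume $e>0$. If $\phi(\lambda)=1$, then $\phi$ extends over $D_e\simeq T^2$ with infinite image, so (R2) gives $\rho(B_e,\phi)=-1$. In particular $\rho(B_e,u)=-1$, and the second case follows.

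If $\phi(\lambda)\ne1$, then $\phi$ is injective on the center $\langle\lambda\rangle$ of the nilpotent group $\pi_1(B_e)$, and hence is injective. So $\brho(B_e,\phi)$ equals $x_e=\rho(B_e,\mathrm{id})+1$. Applying~\eqref{eq:mult} to $B_1$ gives $x_e=ex_1$.

Now consider the fiberwise double cover $B_1\to B_2$, with character $\alpha$. It extends to a cover $D_1\to D_2$ branched along the zero section $S$, and the involution acts trivially on $H_2(D_1)$. By the $G$-signature formula~\cite[Lemma 3.1]{CG78}, $\rho(B_2,\alpha)$ is a multiple of $\sign(D_2)-\frac12[S]^2=0$. Therefore (R3) gives $x_1-1=2(2x_1-1)$, that is, $x_1=1/3$.
\end{proof}

\subsection{The splitting formula}
Let $F$ be a genus one surface with one boundary component. Suppose that a $3$-manifold with an admissible $\phi$ has a boundary torus $T$ with $u|_T\neq0$, and that $f,\lambda_T$ is a basis of $H_1(T;\Z)$. To \emph{cap $T$ along $f$} is to attach $F\times S^1$, matching $\partial F$ with $\lambda_T$ and $S^1$ with $f$. We extend $u$ so that it vanishes on $F$. On the cap we use the identity of $\pi_1(F\times S^1)$ if $T$ survives, and the projection to $\pi_1(S^1)$ otherwise. Amalgamating over the image of $\pi_1(T)$ gives an admissible extension $\hat\phi$ of $\phi$.

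For a knot $K$, let $\hat X_K$ be $X_K$ capped along the meridian. For $\phi$ admissible with respect to a nonzero class on $X_K$, define
\[
\rho_K(\phi)=\brho(\hat X_K,\hat\phi).
\]
This depends only on $K$ and $\ker\phi$. It vanishes if $\ker\phi$ is the commutator subgroup.

Let $M$ be a closed connected oriented $3$-manifold with a class $u$. A \emph{splitting} of $M$ is a nonempty family of disjoint tori cutting it into pieces of two designated types:
\begin{itemize}
\item knot exteriors $X_{K_j}$, with $u$ nonzero on the meridian;
\item Seifert fibered spaces, with $u$ nonzero on the regular fiber.
\end{itemize}
Each side of a splitting torus $T$ has a preferred slope, namely the meridian or the fiber. Choose one side and orient $T$ as its boundary. Choose a basis $\mu,\lambda$ of $H_1(T;\Z)$ with $u(\mu)=d_T$ and $u(\lambda)=0$, oriented like the meridian and longitude on the boundary of a knot exterior. Let the preferred slopes on the chosen side and on the other side be proportional to $\mu+s\lambda$ and $\mu+s'\lambda$. The \emph{weight} of $T$ is
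\[
w(T)=s-s'\in\Q .
\]
It does not depend on the choices. A splitting lifts to each cyclic cover $M_r$, provided that we allow covers of knot exteriors as pieces. A torus covering $T$ with degree $k$ has weight $k\,w(T)$.

\begin{prop}\label{prop:split}
There is a sign $\varepsilon=\pm1$, depending only on orientation conventions, such that for every splitting of $M$ and every admissible $\phi$,
\[
\brho(M,\phi)=\sum_j\rho_{K_j}(\phi)+\frac{\varepsilon}{3}\sum_{T\text{ survives}}w(T).
\]
\end{prop}

\begin{proof}
We may assume that $u$ is primitive. Let $r>0$ be a common multiple of the values of $u$ on all preferred slopes, and pass to $M_r$.

A Seifert piece whose fiber $f$ has $u(f)\ne0$ carries a circle action. Averaging a closed form representing $u$ exhibits the piece as a mapping torus whose monodromy has order dividing $u(f)$. Its preimage in $M_r$ is therefore a union of products $\Sigma\times S^1$, where $u|_\Sigma=0$ and $S^1$ covers $f$. A piece $X_{K_j}$ on whose meridian $|u|$ equals $d$ is covered by $d$ copies of its $(r/d)$-fold cyclic cover. A torus $T$ has $d_T$ lifts. On each lift $T'$, both preferred slopes meet $\lambda_{T'}$ once, and they differ by $w(T')=r\,w(T)/d_T$ copies of $\lambda_{T'}$.

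Cut $M_r$ along all the lifted tori, and cap each boundary component along its preferred slope. Call the result $M^0$. Its components are products of closed surfaces with $S^1$, on which we use $\hat\phi$, and cyclic covers of the $\hat X_{K_j}$, on which we use the pullback of $\hat\phi$. Lemma~\ref{lem:product} and~\eqref{eq:mult} give
\[
\brho(M^0)=r\sum_j\rho_{K_j}(\phi).
\]
Let $M^1$ be the disjoint union of $M_r$ and, for each $T'$, the union $(F\cup-F)\times S^1$ of its two caps. On this product we use the identity homomorphism if $T'$ survives, and the projection to $\pi_1(S^1)$ otherwise. Then $\brho(M^1)=r\,\brho(M,\phi)$.

Apply Lemma~\ref{lem:cut}, taking $X$ to be the disjoint union of all the pieces and caps, and $Q_i$ to be the collars that join them in $M^i$. The manifold $B$ has one component for each $T'$, made of four collars. This component is a torus bundle whose monodromy fixes $\lambda_{T'}$ and takes one preferred slope to the other. Hence it is $B_e$ with fiber $\lambda_{T'}$ and $e=\varepsilon w(T')$, for a universal sign $\varepsilon$. By Lemma~\ref{lem:nil}, the lifts of $T$ together contribute $\varepsilon r\,w(T)/3$ if $T$ survives, and $0$ otherwise. Dividing by $r$ finishes the proof.
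\end{proof}

\begin{ex}\label{ex:weights}
The zero-surgery on a connected sum of knots $J_i$ is the union of the $X_{J_i}$ and the product of a planar surface with a circle, the circle being the meridian. If $J_i=K_{p,q}$, then $X_{J_i}$ splits further into $X_K$ and a cable space. The fiber of the cable space is $q\mu+p\lambda$ on the \emph{inner} torus $\partial X_K$, and $pq\mu+\lambda$ on the \emph{outer} torus $\partial X_{J_i}$. Thus
\[
w(\text{inner})=-\frac pq,\qquad w(\text{outer})=\frac1{pq}.
\]
If $X_{J_i}$ is itself taken as a knot exterior piece, then its boundary has weight $0$.
\end{ex}

\section{Cables and the proof of Theorem~\ref{thm:main}}

\subsection{Infinite order}
For a general companion $K$ we cannot evaluate the terms $\rho_K(\phi)$. We make them cancel instead, by using a slice disk for a multiple of $K$.

\begin{proof}[Proof of Theorem~\ref{thm:main}(1)]
Suppose that $aK$ and $cK_{p,q}$ are slice, where $a,c\ge1$, and let $V$ and $W$ be the respective disk exteriors. Write $p=\ell n$, where $\ell\geq 1$ is a power of $2$ and $n$ is odd. Then $W_\ell$ is a rational homology circle. By Example~\ref{ex:weights}, $\partial W_\ell$ has a splitting with $c\ell$ copies of $X_K$, each bounded by an inner torus of weight $-p/q$, and with $c$ outer tori of weight $\ell/(pq)$. The manifold $\partial V$ has a splitting with $a$ copies of $X_K$ and all weights zero. Give $W_\ell$ its primitive class $u$, and give $V$ the class equal to $n$ times its generator. Both classes take the value $n$ on the meridian of every copy of $X_K$.

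\medskip\noindent\textbf{Step 1: compatible coefficient systems.}
Take $a$ copies of $W_\ell$ and $c\ell$ copies of $V$. Join the $i$th copy of $X_K$ in the $j$th copy of $W_\ell$ to the $j$th copy of $X_K$ in the $i$th copy of $V$ by a cylinder $X_K\times[0,1]$. This gives a graph of spaces over a finite bipartite graph $\mathcal G$. Let $Y$ be its pullback to the universal covering tree of $\mathcal G$. The classes on the vertex spaces determine a unique class $u$ on $Y$, which is primitive.

Let $\phi$ be the homomorphism of Section~\ref{subsec:nil} for the zero ideal of $\fn(Y)$. The deck transformations of the tree preserve $u$, so they preserve $\ker\phi$. Thus the kernel of $\phi$ on a vertex space or an edge space depends only on its image in $\mathcal G$. In particular, each edge $e$ of $\mathcal G$ has a well-defined number $\rho_e=\rho_K(\phi)$.

\medskip\noindent\textbf{Step 2: every inner torus survives.}
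Suppose that $\phi$ kills the longitude of an edge space $X\cong X_K$. Then a power of this longitude lies in the third lower central subgroup of $\pi_1(\wt Y)$. By compactness, the same holds for the part $Y'$ of $Y$ lying over some finite subtree containing this edge. The Mayer--Vietoris sequence shows that $Y'$ is a rational homology circle.

Put $A=H_1(\wt X)=\Ind_nA_K$. The bivector $\omega_K$ vanishes in $\fn(Y')$, and hence so does the sum of its $n$ translates. This sum is fixed by $t$, so by Lemma~\ref{lem:good} it already vanishes in $\Alt H_1(\wt Y')$. As an operator, it is the identity of $A$. By Lemma~\ref{lem:linear}(1), the kernel $N$ of $A\to H_1(\wt Y')$ satisfies $N^\perp\subset N$.

Cut $Y'$ along $X$ into two branches $Y_1,Y_2$, and let $N_i$ be the kernel of $A\to H_1(\wt Y_i)$. The Mayer--Vietoris sequence gives $N=N_1+N_2$. We claim that the kernel associated with any finite branch is isotropic, and argue by induction on its number of vertices. Let $S$ be the vertex space of $Y_i$ adjacent to $X$. Let $X_f$ run over the other edge spaces of $Y_i$ adjacent to $S$, and let $N_f\subset H_1(\wt X_f)$ be the kernel for the branch beyond $X_f$. For each $x\in N_i$, the Mayer--Vietoris sequence provides $y_f\in N_f$ such that $x+\sum_f y_f$ vanishes in $H_1(\wt S)$. Now $\wt S$ is either $\wt W$ or a union of $n$ copies of the connected infinite cyclic cover of $V$, so the kernel of $H_1(\partial\wt S)\to H_1(\wt S)$ is isotropic. The edge spaces give mutually orthogonal summands of $H_1(\partial\wt S)$, and each $N_f$ is isotropic by induction. It follows that $\langle x,x'\rangle=0$ for all $x,x'\in N_i$, which proves the claim.

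By Lemma~\ref{lem:linear}(3), $A$ has a metabolizer. Under the action of $t^n$, the space $A$ is the orthogonal sum of $n$ copies of $A_K$, so $nK$ is algebraically slice. Torsion elements of the algebraic concordance group have order dividing $4$~\cite{Lev69}, and $n$ is odd. Hence $K$ is algebraically slice, contrary to the hypothesis.

\medskip\noindent\textbf{Step 3: summing over the graph.}
Apply (R4) and Proposition~\ref{prop:split} at each vertex $v$ of $\mathcal G$. At a copy of $V$ we get $\sum_{e\ni v}\rho_e=0$. At a copy of $W_\ell$ in which $b_v\le c$ outer tori survive, Step 2 gives
\[
\sum_{e\ni v}\rho_e=\frac{\varepsilon\ell}{3q}\Big(cp-\frac{b_v}{p}\Big).
\]
Every edge has one endpoint of each type. Summing over each type of vertex therefore gives $\sum_v(cp-b_v/p)=0$, where $v$ runs over the copies of $W_\ell$. Since $p\ge2$, every term is positive, which is a contradiction.
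\end{proof}

\subsection{Linear independence}
Throughout this subsection, $K$ has finite order and $\delta=\Delta_K$ is nontrivial and irreducible. A simple root on the unit circle would give a jump of the signature function, so no root of $\delta$ is a root of unity. The roots of $\delta$ therefore have a common Weil height $h>0$, by Kronecker's theorem. The roots of $\delta(t^p)$ have height $h/p$. Hence the polynomials $\delta(t^p)$, $p\ge1$, are coprime to each other and to all cyclotomic polynomials.

Let $\Bbbk$ be the subfield of $\Q[\tau^{\pm1}]/(\delta)$ fixed by $\tau\mapsto\tau^{-1}$. For $K'=\pm K$, the module $A_{K'}$ is simple, and
\[
\Alt A_{K'}=Z_{K'}\oplus(\tau-1)\Alt A_{K'},
\]
where $Z_{K'}$ is the fixed subspace of $\tau$. It consists of the self-adjoint module endomorphisms of $A_{K'}$. Thus $Z_{K'}=\Bbbk$, with $\omega_{K'}$ corresponding to $1$. Since $H_2(\wt X_{K'})=0$, we may regard $\Alt A_{K'}$ as a central ideal of $\fn(X_{K'})$. Let $\psi_0$ and $\psi_1$ be the coefficient systems on $X_{K'}$ given by the ideals $\Alt A_{K'}$ and $(\tau-1)\Alt A_{K'}$, respectively.

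Fix $p\ge1$ and consider a slice knot
\begin{equation}\label{eq:J}
J=J_0\#(K_1)_{p,q_1}\#\cdots\#(K_N)_{p,q_N},\qquad K_i=\pm K,
\end{equation}
where $\Delta_{J_0}$ is coprime to $\delta(t^p)$. When $p=1$, we take $q_i=1$. Let $W$ be a disk exterior for $J$, and let $H$ be the sum of the primary parts of $H_1(\wt W)$ belonging to the factors of $\delta(t^p)$. The corresponding part of $A_J$ is
\[
A=A_1\oplus\dots\oplus A_N,\qquad A_i=\Ind_pA_{K_i},
\]
and $P=\ker(A\to H)$ is a metabolizer of $A$. Write $Z_i=Z_{K_i}\subset\Alt A$. For a good divisor $m$ of $p$, let $U_m$ be the $\Phi_m$-primary part of $\Alt H$. Projection gives maps $Z_i\to U_m$.

\begin{lem}\label{lem:relation}
Let $C\subset U_m$ be a submodule such that each map $Z_i\to U_m/C$ is injective or zero. Let $I$ be the set of $i\in\{1,\dots,N\}$ for which it is injective. Then
\[
\sum_{i\in I}\rho_{K_i}(\psi_1)+\sum_{i\notin I}\rho_{K_i}(\psi_0)=\frac{\varepsilon\,\nu_m}{3}\sum_{i\in I}\frac1{q_i},
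\]
where $\nu_1=p-1/p$, and $\nu_m=p$ for $m>1$.
\end{lem}

\begin{proof}
Make $H\oplus U_m/C$ a Lie algebra in which $U_m/C$ is central and the bracket of $x,y\in H$ is the image of $x\wedge y$. We define a $t$-equivariant Lie homomorphism $\theta\colon\fn(W)\to H\oplus U_m/C$. Its first component is $\fn(W)\to H_1(\wt W)\to H$. For the second, project to the $\Phi_m$-primary part of $\fn(W)$, identify it with that of $\Alt H_1(\wt W)$ by Lemma~\ref{lem:good}, and map to $U_m/C$. Let $\phi=\phi_{\ker\theta}$. Then $\brho(M_J,\phi)=0$ by (R4). We evaluate this invariant by Proposition~\ref{prop:split}, with $X_{J_0}$ and the $X_{K_i}$ as the knot exterior pieces.

The map $A_{J_0}\to H$ is zero. So $\theta$ sends $\fn(X_{J_0})$ into the central summand, through a module map $A_{J_0}\to U_m/C$. This map is zero too, because $\Delta_{J_0}(1)=\pm1$ implies that $\Phi_m$ does not divide $\Delta_{J_0}$. Hence $\rho_{J_0}(\phi)=0$.

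The kernel of $A_{K_i}\to H$ is isotropic and $\tau$-invariant, so it is zero. The kernel of $\theta$ on $\fn(X_{K_i})$ therefore lies in $\Alt A_{K_i}$. It contains $(\tau-1)\Alt A_{K_i}$, since $\tau-1=t^p-1$ is invertible on this subspace and nilpotent on $U_m$. Thus, on $X_{K_i}$, the homomorphism $\phi$ has the same kernel as $\psi_1$ if $i\in I$, and as $\psi_0$ otherwise.

The $i$th inner torus survives exactly when $i\in I$. The longitude of the $i$th outer torus maps to the sum of the $p$ translates of the image of $\omega_{K_i}$, because $A_{T_{p,q_i}}$ maps to zero in $H$. In $U_m$, this sum is zero if $m>1$, and it is $p$ times the image of $\omega_{K_i}$ if $m=1$. The lemma now follows from the weights in Example~\ref{ex:weights}.
\end{proof}

Next we determine the relations among the $Z_i$ in $U_m$. An element $s\in\bigoplus_i Z_i=\Bbbk^N$ extends to an operator $\hat s$ on $A$ that commutes with $t$. On $A_i$, this operator is the polynomial in $\tau=t^p$ representing $s_i$. For $\zeta^p=1$, let $D_\zeta$ be the operator on $A\otimes\C$ that multiplies each $t^kA_{K_i}$ by $\zeta^k$. If $\zeta$ has order $m$, then Lemma~\ref{lem:linear}(4) says that
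\begin{equation}\label{eq:kernel}
s\text{ vanishes in }U_m\quad\Longleftrightarrow\quad \hat sD_\zeta\text{ preserves }P\otimes\C .
\end{equation}
For $m=1$, these elements $s$ form a subring of $\Bbbk^N$. It contains the diagonal copy of $\Bbbk$, since $P$ is $t$-invariant. Such a subring consists of the functions that are constant on the blocks of some partition of $\{1,\dots,N\}$. In particular, $Z_i\to U_1$ is zero if $\{i\}$ is a block, and is injective otherwise.

\begin{lem}\label{lem:vanish}
For $K'=\pm K$, we have $\rho_{K'}(\psi_0)=\rho_{K'}(\psi_1)=0$.
\end{lem}

\begin{proof}
Take $p=1$ and $J=NK'$, with $N\geq 1$ chosen so that $J$ is slice. The module $A_{K'}$ has no metabolizer, so by Lemma~\ref{lem:linear}(2) no block is a singleton. Apply Lemma~\ref{lem:relation} with $m=1$, first with $C=U_1$ and then with $C=0$. Here $\nu_1=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(2)]
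Suppose that a nontrivial linear combination $J$ of the given cables is slice. Choose a winding number $p\ge2$ that occurs in it, and collect the summands with other winding numbers into $J_0$. Since $-(K_{p,q})=(-K)_{p,-q}$, this puts $J$ in the form~\eqref{eq:J}, with $N\ge1$ and $q_i+q_j\ne0$ for all $i,j$. By Lemmas~\ref{lem:relation} and~\ref{lem:vanish},
\begin{equation}\label{eq:sum}
\sum_{i\in I}\frac1{q_i}=0
\end{equation}
for every set $I$ that arises in Lemma~\ref{lem:relation}.

Suppose first that some index $i$ lies in a block $\beta$ with at least two elements. Take $m=1$. For $C=0$, the set $I$ is the union $I_0$ of the blocks that are not singletons. Now let $C$ be the image of $Z_i$, which is a submodule because $t$ fixes it. The description of the relations above shows that Lemma~\ref{lem:relation} applies, with $I=I_0\smallsetminus\{i\}$ if $|\beta|\ge3$, and $I=I_0\smallsetminus\beta$ if $\beta=\{i,j\}$. Subtracting the two instances of~\eqref{eq:sum} gives $1/q_i=0$ or $1/q_i+1/q_j=0$. Both are impossible.

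So all blocks are singletons, and $P=\bigoplus_i P_i$, where $P_i$ is a metabolizer of $A_i$. We claim that there is a $p$th root of unity $\zeta$ of prime power order $m$ such that $D_\zeta$ does not preserve $P_1\otimes\C$. Otherwise, since $D_\zeta D_{\zeta'}=D_{\zeta\zeta'}$, every $D_\zeta$ would preserve it. So would their average, which on $A_1$ is the projection onto $A_{K_1}$. Then $P_1\cap A_{K_1}$ would be a $\tau$-invariant Lagrangian of the simple module $A_{K_1}$, which is impossible.

Fix such $\zeta$ and $m$. A nonzero element of $\Bbbk$ acts on each $P_i$ as an automorphism. By~\eqref{eq:kernel}, each map $Z_i\to U_m$ is therefore injective or zero, and $Z_1\to U_m$ is injective. The image of $Z_i$ lies in $\Alt(A_i/P_i)$, and these submodules of $\Alt H$ are independent. Hence replacing $C=0$ by the submodule generated by the image of $Z_1$ removes exactly the index $1$ from $I$. Now~\eqref{eq:sum} gives $1/q_1=0$, a contradiction.
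\end{proof}

The knot $E$ is negative amphichiral and $\Delta_E=t^2-3t+1$, so Theorem~\ref{thm:eight} follows.

\section{Iterated torus knots and the proof of Theorem~\ref{thm:torus}}

A nontrivial iterated torus knot is described by a sequence $(p_1,q_1;\dots;p_n,q_n)$ of coprime pairs with all $p_a\ge2$ and $|q_1|>p_1$. It is obtained from $T_{p_1,q_1}$ by cabling with the remaining pairs in order. Its concordance inverse is obtained by changing the sign of every $q_a$.

The exterior of the $a$th stage of this construction is bounded by a torus $T_a$. When the knot is a summand of $J$, these tori belong to a splitting of $M_J$, in which we regard the torus knot exterior and the cable spaces as Seifert pieces. As in Example~\ref{ex:weights},
\begin{equation}\label{eq:iterweights}
d_a:=d_{T_a}=p_{a+1}\cdots p_n,\qquad w(T_a)=\frac1{p_aq_a}-\frac{p_{a+1}}{q_{a+1}},
\end{equation}
where $d_n=1$ and the last term is omitted for $a=n$. The $d_a$ are distinct. The weights are nonzero, since $p_{a+1}$ does not divide $q_{a+1}$.

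For such a torus $T$, let $K_T$ be the stage whose exterior it bounds, and put $A_T=\Ind_{d_T}A_{K_T}$. This is an orthogonal summand of $A_J$.

\begin{lem}\label{lem:nometa}
The module $A_T$ has no metabolizer.
\end{lem}

\begin{proof}
For $T=T_a$, the order of $A_T$ is
\begin{equation}\label{eq:order}
\prod_{b\le a}\frac{(t^{p_b|q_b|d_b}-1)(t^{d_b}-1)}{(t^{p_bd_b}-1)(t^{|q_b|d_b}-1)}.
\end{equation}
This is a product of cyclotomic polynomials, so a metabolizer would force it to be a square up to units. The polynomials $t^k-1$ are multiplicatively independent modulo squares and units, as one sees by considering $\Phi_k$ for the largest $k$ in a putative relation. Discard the factors of~\eqref{eq:order} with $|q_b|=1$, which equal $1$. For the largest remaining $b$, the term $t^{d_b}-1$ occurs exactly once, since all the other exponents are larger. Hence~\eqref{eq:order} is not a square.
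\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:torus}]
Let $J=J_1\#\cdots\#J_N$ be a slice connected sum of nontrivial iterated torus knots, with $N\ge1$. By induction on $N$, it suffices to find two summands whose sequences differ exactly by the signs of all the $q_a$. Let $W$ be a disk exterior, and let $P\subset A_J$ be its metabolizer. Write $\Alt H_1(\wt W)=U\oplus U'$, where $U$ is the sum of the $\Phi_m$-primary parts over all good $m$, and $U'$ is the sum of the other primary parts. For each splitting torus $T$, let $c_T\in U$ be the component of the image of $\omega_{K_T}$, and let $C_T$ be the submodule it generates.

\medskip\noindent\textbf{Step 1: $C_T$ is nonzero and determines $d_T$.}
It suffices to show that, for good $m$, the $\Phi_m$-primary component of $c_T$ is nonzero exactly when $m\mid d_T$. One direction holds because $t^{d_T}$ fixes $c_T$. Conversely, suppose that $m\mid d_T$ and that this component vanishes. Let $\zeta$ have order $m$. By Lemma~\ref{lem:linear}(4), $P\otimes\C$ is preserved by the operator that equals $\zeta^k$ on $t^kA_{K_T}$ and $0$ on $A_T^\perp$. The $m$th power of this operator is the projection onto $A_T$. This contradicts Lemmas~\ref{lem:linear}(2) and~\ref{lem:nometa}.

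\medskip\noindent\textbf{Step 2: the weights balance.}
For a submodule $C\subset U$, the image $\fa$ of $C\oplus U'$ in $\fn(W)$ is a central $t$-invariant ideal. By Lemma~\ref{lem:good}, $T$ survives under $\phi_\fa$ exactly when $c_T\notin C$. The splitting has only Seifert pieces, so (R4) and Proposition~\ref{prop:split} give $\sum_{c_T\notin C}w(T)=0$. For $C=0$, Step 1 shows that this is the sum over all $T$. Subtracting, we obtain $\sum_{C_T\subset C}w(T)=0$ for every $C$. Induction on $\dim C$ now gives
\begin{equation}\label{eq:balance}
\sum_{C_T=C}w(T)=0 .
\end{equation}
Since the weights are nonzero, every $T$ has a \emph{partner}, meaning a torus $T'\ne T$ with $C_{T'}=C_T$. By Step 1 we have $d_{T'}=d_T$, so $T'$ belongs to a different summand.

\medskip\noindent\textbf{Step 3: two summands cancel.}
Let $T$ be the outermost torus of $J_1$. A partner $T'$ has $d_{T'}=1$, so it is the outermost torus of another summand, say $J_2$. Both $\omega_{J_1}$ and $\omega_{J_2}$ are fixed by $t$, and hence $c_T=x\,c_{T'}$ for some $x\in\Q^\times$. By Lemma~\ref{lem:linear}(1), the operator $\omega_{J_1}-x\,\omega_{J_2}$ preserves $P$. The projection onto $A'=A_{J_1}\oplus A_{J_2}$ is a polynomial in this operator. Thus $P=P'\oplus P''$, with $P'$ a metabolizer of $A'$ and $P''$ a metabolizer of $A''=A'^\perp$.

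The modules $C_T$ for the tori of $J_1$ and $J_2$ lie in $\Alt(A'/P')$, while all the others lie in $\Alt(A''/P'')$. These two submodules of $\Alt H_1(\wt W)$ meet trivially. So every torus of $J_1$ has exactly one partner, which lies in $J_2$, and conversely. These partners have the same value of $d$, and they have opposite weights by~\eqref{eq:balance}.

Let $(p_a,q_a)$ and $(p'_a,q'_a)$ be the sequences of $J_1$ and $J_2$. Comparing the $d_a$ shows that they have the same length $n$, and that $p'_a=p_a$ for $a\ge2$. Comparing the weights~\eqref{eq:iterweights} from $a=n$ downwards gives $q'_a=-q_a$ for $a\ge2$, and then $p'_1q'_1=-p_1q_1$. Finally, $A'$ has a metabolizer, so $\Delta_{J_1}\Delta_{J_2}$ is a square up to units. By~\eqref{eq:order}, so is
\[
(t^{p_1d_1}-1)(t^{|q_1|d_1}-1)(t^{p'_1d_1}-1)(t^{|q'_1|d_1}-1).
\]
Hence $\{p_1,|q_1|\}=\{p'_1,|q'_1|\}$. Our normalization gives $p'_1=p_1$ and $q'_1=-q_1$, so $J_2=-J_1$.

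An algebraic knot has all $q_a>0$. In a slice linear combination of algebraic knots, each pair just found therefore consists of one of these knots and its own inverse. So every coefficient is zero.
\end{proof}

\section{Concluding remarks}\label{sec:remarks}

\subsection{Disks with negative double points}
We now work smoothly. Consider a spin rational homology $3$-sphere $Y$ with an involution that preserves the orientation and the spin structure, and whose fixed set is nonempty of codimension two. Konno, Miyazawa, and Taniguchi~\cite[Theorem 1.1]{KMT21} associate with it a number $\kappa(Y)$, which vanishes for $S^3$ with its standard involution. They prove that
\begin{equation}\label{eq:KMT}
-\frac{\sign(Z)}{16}+\kappa(Y_0)\le b^+(Z)-b^+_\iota(Z)+\kappa(Y_1)
\end{equation}
for every connected spin cobordism $Z$ from $Y_0$ to $Y_1$ with $b_1(Z)=0$, equipped with an involution $\iota$ that extends the given ones and preserves the orientation and the spin structure. Here $b^+_\iota$ is the maximal dimension of a positive definite subspace of $H^2(Z;\mathbb R)$ fixed by $\iota$.

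Write $2n=\ell n'$, where $\ell$ is a power of $2$ and $n'$ is odd. Let $\Sigma_\ell$ denote the $\ell$-fold cyclic branched cover, with its unique spin structure and its deck transformation of order two. Kang, Park, and Taniguchi~\cite[Section 1.2]{KPT25} prove that
\begin{equation}\label{eq:KPT}
\kappa\big(\Sigma_\ell(cE_{2n,-1})\big)\ge\tfrac12\qquad\text{for all }c\ge1 .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:clasp}]
Suppose that $J=cE_{2n,1}$ bounds such a disk, with $g$ double points. Consider the $\ell$-fold cyclic cover of $B^4$ branched along it. Over each double point, it is modeled on the singularity $z^\ell=xy$, with the opposite of the complex orientation. Let $Z$ be obtained by taking the minimal resolution at each of these points. The exceptional spheres form $g$ chains, each consisting of $\ell-1$ spheres of square $+2$. They span a positive definite subspace of dimension $g(\ell-1)$.

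The deck transformation of order two lifts to an involution $\iota$ of $Z$. Locally it is $z\mapsto-z$, which belongs to the connected group of diagonal automorphisms of the singularity. Hence $\iota$ fixes the classes of the exceptional spheres.

The minimal resolution of $z^\ell=xy$ is diffeomorphic, relative to the boundary, to its Milnor fiber~\cite{Bri66}. So $Z$ is diffeomorphic to the $\ell$-fold cover of $B^4$ branched along the embedded genus $g$ surface obtained by smoothing the double points. Such a cover is spin, since it is a regular level set in $B^4\times\C$. The standard computations for prime power branched covers (see~\cite{Vir73,CG78}) give
\[
H_1(Z;\Z_2)=0,\qquad b_2(Z)=2g(\ell-1),\qquad \sign(Z)=\sum_{\zeta^\ell=1}\sigma_J(\zeta)=0 ,
\]
where $\sigma_J$ is the Levine--Tristram signature. Thus the spin structure is unique, so $\iota$ preserves it, and $b^+(Z)=g(\ell-1)=b^+_\iota(Z)$.

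Remove an invariant ball about a generic point of the branch set. This makes $Z$ a cobordism from $-\Sigma_\ell(J)=\Sigma_\ell(cE_{2n,-1})$ to $S^3$. Then~\eqref{eq:KMT} gives $\kappa(\Sigma_\ell(cE_{2n,-1}))\le0$, contradicting~\eqref{eq:KPT}.
\end{proof}

\begin{rem}\label{rem:clasp}
Smoothness is essential here. The knot $E$ can be unknotted by one crossing change of either sign, so the integral Blanchfield form of $E_{2n,1}$ is presented by each of the $1\times1$ matrices $\pm(t^{2n}-3+t^{-2n})$. By~\cite{BF14}, one crossing change of either sign converts $E_{2n,1}$ into a knot with trivial Alexander polynomial, and such a knot is topologically slice by Freedman's theorem.
\end{rem}

\subsection{Remaining questions}
We do not know whether Theorem~\ref{thm:main}(2) holds for every knot of finite order that is not algebraically slice. Our proof of independence uses irreducibility to separate the winding numbers and to identify the coefficient systems on the companions. We have also not determined the least number of positive double points in a smoothly immersed disk bounded by $E_{2n,1}$ for $n\geq 2$, a problem raised in~\cite{KPT24}.

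\end{document}
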